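\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^n_{\mathbb C}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
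\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A Bochner proof of the rigidity of maximal representations]{A Bochner proof of the rigidity of maximal representations of uniform complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof of the theorem of Koziarz and Maubon on maximal representations of uniform lattices of $\SU(n,1)$, $n\geq 2$, in classical Hermitian Lie groups: the target must be $\SU(p,q)$ with $p\geq qn$, the representation is reductive, and it admits a holomorphic or antiholomorphic equivariant map. An explicit formula turns the minors of the Higgs field into a holomorphic section of an auxiliary Higgs bundle, killed by the Higgs field of that bundle. The Bochner formula for this section gives both the Milnor--Wood inequality and its equality case. Neither foliations nor homogeneous dynamics are used, and the proof applies to every compact K\"ahler manifold with ample canonical bundle.
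\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Superrigidity fails in general for lattices of $\SU(n,1)$, so that a linear representation of such a lattice need not come from the ambient group. When $n\geq 2$ some rigidity survives. W.~Goldman and J.~Millson~\cite{GM} showed for instance that a uniform lattice of $\SU(n,1)$ has no essential deformation in $\SU(m,1)$. The global form of this phenomenon concerns representations in Lie groups of Hermitian type, and it is expressed by a characteristic number.

\medskip

Let $\Gamma$ be a torsion free uniform lattice of $\SU(n,1)$ and let $X=\Gamma\backslash\HH$, with the K\"ahler form $\omega$ of holomorphic sectional curvature $-1$. Let $G$ be a simple noncompact Lie group of Hermitian type. We scale the invariant K\"ahler form $\omega_\Y$ of its symmetric space $\Y$ so that the least holomorphic sectional curvature is $-1$. The \emph{Toledo invariant} of a homomorphism $\rho:\Gamma\to G$ is
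\[
\tau(\rho)=\frac1{n!}\int_X f^*\omega_\Y\wedge\omega^{n-1},
\]
where $f:\HH\to\Y$ is a smooth $\rho$-equivariant map. It is independent of $f$ and constant along paths of homomorphisms. M.~Burger and A.~Iozzi~\cite{BI07} proved the \emph{Milnor--Wood inequality} $|\tau(\rho)|\leq\rk(\Y)\vol(X)$, and $\rho$ is called \emph{maximal} if $|\tau(\rho)|=\rk(\Y)\vol(X)$. It is called \emph{reductive} if the Zariski closure of its image is a reductive group.

For $n\geq2$, maximal representations were described by K.~Corlette~\cite{Cor} when $\Y$ has rank one, and by V.~Koziarz and J.~Maubon~\cite{KM08} for most classical targets of rank two. M.~Burger, A.~Iozzi and A.~Wienhard~\cite{BIW} showed that they are always reductive, and M.~B.~Pozzetti~\cite{Poz} excluded Zariski dense ones in $\SU(p,q)$, $p>q>1$. The classical groups were then settled by Koziarz and Maubon~\cite{KM17}. The purpose of this paper is to give a simpler proof of their result.

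\begin{theo}[Koziarz--Maubon]\label{main}
Let $\Gamma\subset\SU(n,1)$ be a torsion free uniform lattice, $n\geq2$, and let $G$ be one of the groups $\SU(p,q)$ $(p\geq q\geq1)$, $\SO_0(p,2)$ $(p\geq3)$, $\Sp(m,\R)$ $(m\geq2)$, $\SO^*(2m)$ $(m\geq4)$. Suppose that $\rho:\Gamma\to G$ is maximal. Then $G=\SU(p,q)$ with $p\geq qn$, the representation $\rho$ is reductive, and some $\rho$-equivariant map $f:\HH\to\Y$ is holomorphic or antiholomorphic.
\end{theo}

The proof also recovers the geometry of this map, as in~\cite{KM17}.

\begin{coro}\label{geodesic}
The map $f$ provided by the proof of Theorem~\ref{main} is a totally geodesic embedding, and $f^*\omega_\Y=\pm q\,\omega$. In particular $\rho$ is faithful and discrete.
\end{coro}

The metric of $X$ enters the argument only through its Ricci curvature, so that we obtain the following extension with almost no additional work.

\begin{coro}\label{ample}
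Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ with ample canonical bundle, and let $\omega$ be a K\"ahler form in the class $\frac{4\pi}{n+1}c_1(K_X)$. Let $G$ be as in Theorem~\ref{main}. Then $|\tau(\rho)|\leq\rk(\Y)\vol(X)$ for every $\rho:\pi_1(X)\to G$. If equality holds, then $X$ is a quotient of $\HH$ and the conclusions of Theorem~\ref{main} and Corollary~\ref{geodesic} hold.
\end{coro}

For targets of rank at most two, a statement of this kind was proved in~\cite{KM10} on smooth varieties of general type, and in~\cite{CG} on klt ones. We do not know of a reference in higher rank.

\medskip

The proof in~\cite{KM17} lifts the Higgs bundle of $\rho$ to the projectivized tangent bundle of $X$, which is foliated by complex geodesics. It constructs an invariant transverse measure, develops a stability theory for sheaves along the leaves, and controls the locus where the Higgs field drops rank by means of Ratner's orbit closure theorem. The groups $\SO^*(2m)$ with $m$ odd require a further analysis of pencils of matrices. P.-E.~Chaput and J.~Maubon~\cite{CM} later gave a uniform treatment which includes the exceptional groups, and which rests on the same foliation. Exceptional groups and non uniform lattices are not considered here.

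Our proof takes place on $X$ and involves only vector bundles. Let $(E,\theta)$ be the Higgs bundle of a reductive representation in $\SU(p,q)$. The maximal nonvanishing minors of one component of $\theta(\xi)$ form a polynomial $\sigma(\xi)$ in the tangent vector $\xi$, with values in a tensor bundle of $E$, and $\theta(\xi)\sigma(\xi)=0$. This is weaker than being killed by the Higgs field, since the same vector $\xi$ occurs twice. The main observation (Lemma~\ref{extension}) is that the expression
\[
\Phi\big((s,\xi),(t,\eta)\big)=e^{\theta(\xi)/s}\,\sigma(s\eta-t\xi)
\]
is a polynomial in two vectors of $\OO_X\oplus T_X$, and that $\Phi$ \emph{is} killed by the Higgs field once $\OO_X\oplus T_X$ is given its natural Higgs structure. The Bochner formula for $\Phi$ yields the Milnor--Wood inequality. In the equality case $\Phi$ is parallel and equivariant under $\SL(n+1,\C)$, so that the rank never drops. The theorem then follows by linear algebra in one fibre and an average over $X$.

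\medskip

Several ingredients are borrowed. The Higgs bundle $\OO_X\oplus T_X$ is the one C.~Simpson used for uniformization~\cite[\S 9]{S1}. Its symmetric powers are compared with Higgs subsheaves generated by a determinant in the work of M.~M\"oller, E.~Viehweg and K.~Zuo on Arakelov inequalities~\cite{VZ,MVZ}. The two subspaces encoded by $\sigma(\xi)$ are those of the Higgs bundle proof of the Milnor--Wood inequality on curves~\cite{Xia,BGG}, which~\cite{KM17} applies along leaves. The use of Hartogs' theorem in Lemma~\ref{holomorphic} adapts an argument of~\cite{KM17}, and the embeddings in $\SU(m,m)$ of \S\ref{sec:SpSO} are used there in the same way. The strict inequality for $\SO_0(p,2)$ was first obtained, in a stronger form, in~\cite{KM08}. What we believe to be new is Lemma~\ref{extension} and its use through Proposition~\ref{key}.

Apart from textbook material, the proof of Theorem~\ref{main} quotes two things: the construction of a Higgs bundle from a reductive representation (\S\ref{sec:harmonic}), and the deformation of an arbitrary representation to a reductive one (\S\ref{sec:others}).

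\section{Higgs bundles on K\"ahler manifolds}

We write $T$ for the holomorphic tangent bundle of $X$. Hermitian products are linear in the first variable, and the one on $T$ is normalized by $\omega(\xi,\bar\eta)=2i\la\xi,\eta\ra$. The letters $e_1,\dots,e_n$ denote an orthonormal basis of a fibre of $T$, and $\|\cdot\|$ is the Hilbert--Schmidt norm. The normalized degree of a complex vector bundle $M$ on $X$ is
\[
\delta(M)=\frac{4\pi}{\vol(X)}\cdot\frac1{n!}\int_X c_1(M)\wedge\omega^{n-1}.
\]
If $M$ is holomorphic and Hermitian, with Chern curvature $\Theta$, then $c_1(M)$ is represented by $\frac i{2\pi}\tr\Theta$. Hence $\delta(M)$ is the mean value over $X$ of $\frac1n\sum_j\tr\Theta(e_j,\bar e_j)$, that is, the mean value of $\tr\Theta(\xi,\bar\xi)$ over all unit vectors $\xi\in T$.

\subsection{Einstein metrics and the Bochner formula}\label{sec:bochner}

A \emph{Higgs bundle} $(F,\theta)$ is a holomorphic vector bundle $F$ with a holomorphic bundle map $\theta:T\to\End F$ whose values at each point commute with one another. Given a Hermitian metric on $F$, with Chern connection $\nabla$ and curvature $\Theta$, we say that $(F,\theta)$ is \emph{Einstein with constant $c\in\R$} if
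\[
\frac1n\sum_j\Big(\Theta(e_j,\bar e_j)+[\theta(e_j),\theta(e_j)^*]\Big)=c\,\id_F .
\]
On duals, tensor products, symmetric and exterior powers, the operators $\Theta$, $\theta(\xi)$ and $\theta(\xi)^*$ all act by the Leibniz rule. These operations therefore preserve the Einstein condition: constants add under tensor product and change sign under duality.

A holomorphic line bundle $M$, with zero Higgs field, has an Einstein metric with constant $\delta(M)$. Indeed, a conformal change of metric adds a Laplacian to the left hand side, and every smooth function of mean zero on $X$ is a Laplacian.

The following vanishing lemma is standard.

\begin{lemma}\label{bochner}
Let $(F,\theta)$ be Einstein with constant $c$, and let $\Phi\not\equiv0$ be a holomorphic section of $F$ such that $\theta(\xi)\Phi=0$ for all $\xi\in T$. Then $c\geq0$. If $c=0$, then $\Phi$ is parallel and $\theta(\xi)^*\Phi=0$ for all $\xi\in T$.
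\end{lemma}

\begin{proof}
Since $\Phi$ is holomorphic, $\partial\bar\partial|\Phi|^2(\xi,\bar\xi)=|\nabla_\xi\Phi|^2-\la\Theta(\xi,\bar\xi)\Phi,\Phi\ra$. The Einstein condition and $\theta(e_j)\Phi=0$ give
\[
\sum_j\partial\bar\partial|\Phi|^2(e_j,\bar e_j)=\sum_j\Big(|\nabla_{e_j}\Phi|^2+|\theta(e_j)^*\Phi|^2\Big)-nc\,|\Phi|^2 .
\]
The left hand side has integral zero on the compact K\"ahler manifold $X$.
\end{proof}

\subsection{Harmonic Higgs bundles}\label{sec:harmonic}

Let $\rho$ be a reductive representation of $\Gamma=\pi_1(X)$ in one of the groups of Theorem~\ref{main}, or in $\U(p,q)$. By Corlette's theorem~\cite{Cor}, there is a $\rho$-equivariant harmonic map $f$ from the universal cover of $X$ to the symmetric space. (For $\U(p,q)$, apply the theorem in $\PU(p,q)$.)

Let $(E,D)$ be the flat complex vector bundle given by $\rho$ and the defining representation of the group. The map $f$ endows $E$ with a positive Hermitian metric. Write
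\[
D=\nabla+\theta+\theta^*,
\]
where $\nabla$ is a metric connection and $\theta$ is a $(1,0)$-form with values in $\End E$. Since $X$ is compact K\"ahler and $f$ is harmonic, the theorem of Siu and Sampson~\cite{Siu,Sam}, in the form given in~\cite[\S1]{S2}, states that $\nabla^{0,1}$ is a holomorphic structure on $E$ and that $(E,\theta)$ is a Higgs bundle for this structure. The equation $D^2=0$ then gives
\begin{equation}\label{flat}
\Theta(\xi,\bar\eta)+[\theta(\xi),\theta(\eta)^*]=0 .
\end{equation}
In particular $(E,\theta)$ is Einstein with constant $0$.

\section{The uniformizing Higgs bundle of a complex hyperbolic manifold}

In this section we prove the estimate from which all cases of Theorem~\ref{main} will be deduced.

\begin{prop}\label{key}
Let $(F,\theta)$ be an Einstein Higgs bundle with constant $0$ on $X$, let $M$ be a holomorphic line bundle, and let $r\geq0$. Let $\sigma\not\equiv0$ be a holomorphic section of $S^rT^*\otimes M^{-1}\otimes F$, seen as a homogeneous polynomial of degree $r$ on $T$. Assume that
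\begin{equation}\label{diag}
\theta(\xi)\,\sigma(\xi)=0\qquad\text{for all }\xi\in T .
\end{equation}
Then $\delta(M)\leq2r$. If $\delta(M)=2r$ and $n\geq2$, then for all $x\in X$ and all $\xi\neq0$ in $T_x$:
\begin{enumerate}
\item[(a)] $\sigma(\xi)\neq0$;
\item[(b)] $\theta(\eta)^*\sigma(\xi)=0$ for all $\eta\in T_x$;
\item[(c)] $|\theta(\eta)\sigma(\xi)|^2=r\,|\sigma(\xi)|^2$ for all unit vectors $\eta\in T_x$ orthogonal to $\xi$.
\end{enumerate}
\end{prop}

Observe that (c) does not depend on the metric chosen on $M$.

\subsection{The Higgs bundle $\OO_X\oplus T$}

Let $E_0=\OO_X\oplus T$, with the metric $|s|^2+|\xi|^2$ and the Higgs field
\[
\theta_0(\zeta)(s,\xi)=(0,s\zeta),\qquad\text{whose adjoint is}\qquad\theta_0(\zeta)^*(s,\xi)=(\la\xi,\zeta\ra,0).
\]
The curvature of $X$ is $\Theta_T(\xi,\bar\eta)\zeta=-\la\xi,\eta\ra\zeta-\la\zeta,\eta\ra\xi$. We shall only use its trace,
\begin{equation}\label{ricci}
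\sum_j\Theta_T(e_j,\bar e_j)=-(n+1)\,\id_T .
\end{equation}
The operator $\sum_j[\theta_0(e_j),\theta_0(e_j)^*]$ equals $-n$ on $\OO_X$ and $1$ on $T$. Hence \emph{$(E_0,\theta_0)$ is Einstein with constant $-1$.}

\subsection{The extension lemma}

With the notation of Proposition~\ref{key}, consider the Higgs bundle
\[
H=S^rE_0^*\otimes S^rE_0^*\otimes M^{-1}\otimes F,
\]
and call $\theta_H$ its Higgs field. An element $\Phi$ of $H_x$ is a polynomial map $\Phi(a,b)$ of bidegree $(r,r)$ from $E_{0,x}\times E_{0,x}$ to $(M^{-1}\otimes F)_x$. By the Leibniz rule, the conditions $\theta_H(\zeta)\Phi=0$ for all $\zeta\in T_x$, and $\theta_H(\zeta)^*\Phi=0$ for all $\zeta\in T_x$, are equivalent respectively to
\begin{align}
\Phi\big(e^{\theta_0(\zeta)}a,\,e^{\theta_0(\zeta)}b\big)&=e^{\theta(\zeta)}\,\Phi(a,b)&&\text{for all }\zeta,a,b,\label{equiv1}\\
\Phi\big(e^{\theta_0(\zeta)^*}a,\,e^{\theta_0(\zeta)^*}b\big)&=e^{\theta(\zeta)^*}\,\Phi(a,b)&&\text{for all }\zeta,a,b.\label{equiv2}
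\end{align}

\begin{lemma}\label{extension}
There is a holomorphic section $\Phi$ of $H$, killed by $\theta_H$, such that
\begin{equation}\label{Phi}
\Phi\big((s,\xi),(t,\eta)\big)=e^{\theta(\xi)/s}\,\sigma(s\eta-t\xi)\qquad\text{whenever }s\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
On the total space of $E_0\oplus E_0$, define $\Phi$ by~\eqref{Phi} where $s\neq0$, and by $e^{\theta(\eta)/t}\sigma(s\eta-t\xi)$ where $t\neq0$. The two definitions agree when $st\neq0$. Indeed,
\[
\frac{\theta(\eta)}t=\frac{\theta(\xi)}s+\frac{\theta(s\eta-t\xi)}{st},
\]
the two terms on the right commute, and the last one kills $\sigma(s\eta-t\xi)$ by~\eqref{diag}. Thus $\Phi$ is holomorphic outside the submanifold $\{s=t=0\}$. This submanifold has codimension~$2$, so $\Phi$ extends holomorphically across it by Hartogs' theorem.

By~\eqref{Phi}, $\Phi$ is homogeneous of degree $r$ in $(s,\xi)$ and of degree $r$ in $(t,\eta)$. Being holomorphic, it is on each fibre a polynomial of bidegree $(r,r)$, and it defines a holomorphic section of $H$.

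Finally $e^{\theta_0(\zeta)}$ replaces $\xi$ by $\xi+s\zeta$ and $\eta$ by $\eta+t\zeta$. This leaves $s\eta-t\xi$ unchanged and multiplies $e^{\theta(\xi)/s}$ by $e^{\theta(\zeta)}$, which proves~\eqref{equiv1}.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Give $M$ an Einstein metric. Then $H$ is Einstein with constant $2r-\delta(M)$. By~\eqref{Phi},
\begin{equation}\label{restrict}
\Phi\big((1,0),(t,\xi)\big)=\sigma(\xi)\qquad\text{for all }t\in\C,
\end{equation}
so $\Phi\not\equiv0$, and Lemma~\ref{bochner} gives $\delta(M)\leq2r$.

Assume that equality holds and that $n\geq2$. Then $\Phi$ is parallel, hence nonzero in every fibre of $H$, and it satisfies both~\eqref{equiv1} and~\eqref{equiv2}. Fix $x\in X$ and $\xi\neq0$ in $T_x$.

\smallskip

(a) The operators $e^{\theta_0(\zeta)}$ and $e^{\theta_0(\zeta)^*}$ preserve the zero set of the polynomial $\Phi_x$. They include all the elementary matrices of the first column and of the first row, so they generate $\SL(E_{0,x})$. As $n+1\geq3$, this group is transitive on the dense set of linearly independent pairs $(a,b)$. Therefore $\Phi_x$ vanishes at no such pair, and $\sigma(\xi)\neq0$ by~\eqref{restrict}.

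\smallskip

(b) The operator $e^{\theta_0(\eta)^*}$ fixes $(1,0)$ and sends $(0,\xi)$ to $(\la\xi,\eta\ra,\xi)$. By~\eqref{equiv2} and~\eqref{restrict}, $e^{\theta(\eta)^*}\sigma(\xi)=\sigma(\xi)$ for all $\eta$. Differentiate at $\eta=0$.

\smallskip

(c) Let $\eta$ be a unit vector orthogonal to $\xi$, and let $u,z$ be small real numbers. The operator $e^{u\theta_0(\eta)^*}e^{z\theta_0(\eta)}$ sends $(1,0)$ to $(1+uz,z\eta)$ and fixes $(0,\xi)$. Hence
\[
e^{u\theta(\eta)^*}e^{z\theta(\eta)}\sigma(\xi)=\Phi\big((1+uz,z\eta),(0,\xi)\big)=(1+uz)^r\,e^{z\theta(\eta)/(1+uz)}\,\sigma(\xi).
\]
Comparing the coefficients of $uz$ gives $\theta(\eta)^*\theta(\eta)\sigma(\xi)=r\,\sigma(\xi)$. Take the Hermitian product with $\sigma(\xi)$.\qed

\section{Representations in $\SU(p,q)$, $p\geq q$}

\subsection{Strategy of the proof}

We work in $\U(p,q)$, which is convenient for the induction of \S\ref{sec:nonred}. We first translate the problem in terms of the two components $\beta$ and $\gamma$ of the Higgs field. We then apply Proposition~\ref{key} to the minors of $\beta$. In the equality case, its assertions (a) and (b) force $\gamma$ to vanish, and (c) gives the bound on $p$. We do not assume that $\beta$ has full rank, so that the result will also apply to $\SO^*(2m)$.

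\subsection{Preliminaries}\label{sec:prelim}

The symmetric space $\Y_{p,q}$ of $\U(p,q)$ is the set of negative definite $q$-dimensional subspaces of $\C^{p,q}$. As a bounded domain it is $\{Z\in M_{p,q}(\C)\mid 1-Z^*Z>0\}$, and its K\"ahler form is
\[
\omega_{p,q}=-2i\,\partial\bar\partial\log\det(1-Z^*Z).
\]
The holomorphic sectional curvature at $0$ in the direction of a matrix $A$ is
\begin{equation}\label{curv}
-\frac{\tr\big((A^*A)^2\big)}{\big(\tr A^*A\big)^2}\in\Big[-1,-\frac1q\Big].
\end{equation}
The form $\omega_{p,q}$ is $2i$ times the trace of the curvature of the tautological rank $q$ bundle.

Let $\rho:\Gamma\to\U(p,q)$ be any representation, and $E$ its flat bundle. A smooth equivariant map $f$ to $\Y_{p,q}$ is the same thing as a smooth negative definite subbundle $W\subset E$ of rank $q$, and the previous remark gives
\begin{equation}\label{toledo}
\tau(\rho)=\delta(W)\vol(X).
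\end{equation}
Complex conjugation of matrices changes $\rho$ to $\bar\rho$, $f$ to $\bar f$, and $\tau(\rho)$ to $-\tau(\rho)$. It is therefore enough to study the case $\tau(\rho)\geq0$.

Assume now that $f$ is harmonic, and let $V$ be the orthogonal complement of $W$. The metric of \S\ref{sec:harmonic} is obtained by changing the sign of the indefinite form on $W$. The connection $\nabla$ is the block diagonal part of $D$ for the orthogonal splitting $E=V\oplus W$, which is thus holomorphic. The Higgs field is off-diagonal, with components
\[
\beta(\xi):W\to V\qquad\text{and}\qquad\gamma(\xi):V\to W .
\]
The $(1,0)$-tangent space of $\Y_{p,q}$ at $W$ is $\Hom(W,V)$. Under this identification $\beta(\xi)=\partial f(\xi)$ and $\gamma(\xi)^*=\bar\partial f(\bar\xi)$, so that $f$ is holomorphic if and only if $\gamma=0$. By~\eqref{flat},
\begin{equation}\label{energy}
\frac1{2i}\,f^*\omega_{p,q}(\xi,\bar\xi)=\tr\Theta_W(\xi,\bar\xi)=\|\beta(\xi)\|^2-\|\gamma(\xi)\|^2 .
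\end{equation}

\subsection{Reductive representations}

\begin{theo}\label{reductive}
Let $f:\HH\to\Y_{p,q}$ be a harmonic map, equivariant under $\rho:\Gamma\to\U(p,q)$, and let $r$ be the largest rank of the maps $\beta(\xi)$, $\xi\in T$. Then $\delta(W)\leq r$. If $\delta(W)=r$ and $n\geq2$, then:
\begin{enumerate}
\item $f$ is holomorphic and $f^*\omega_{p,q}=r\,\omega$;
\item $3r\leq p+q$;
\item if $r=q$, then $p\geq qn$.
\end{enumerate}
\end{theo}

We write $N_\xi\subset W_x$ and $I_\xi\subset V_x$ for the kernel and the image of $\beta(\xi)$, $\xi\in T_x$.

\subsubsection{Milnor--Wood inequality}

Let $M=(\det W)^2$ and $F=\Lambda^{q-r}E\otimes\Lambda^{q+r}E$. The Higgs bundle $F$ is Einstein with constant $0$. For a basis $w_1,\dots,w_q$ of $W_x$, put $w=w_1\wedge\dots\wedge w_q$ and let $\sigma(\xi)$ send $w\otimes w$ to
\[
\sum_{\pi\in\mathfrak S_q}\sgn(\pi)\,\big(w_{\pi(1)}\wedge\dots\wedge w_{\pi(q-r)}\big)\otimes\big(w\wedge\beta(\xi)w_{\pi(q-r+1)}\wedge\dots\wedge\beta(\xi)w_{\pi(q)}\big).
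\]
With the factor $w$ held fixed, this sum is multilinear and alternating in the $w_i$. It therefore defines a holomorphic section $\sigma$ of $S^rT^*\otimes M^{-1}\otimes F$.

If $\rk\beta(\xi)<r$, then $\sigma(\xi)=0$. If $\rk\beta(\xi)=r$, take $w_1,\dots,w_{q-r}$ in $N_\xi$. We see that $\sigma(\xi)\neq0$ and that
\begin{equation}\label{line}
\text{the image of }\sigma(\xi)\text{ is the line }\det N_\xi\otimes\det(W_x\oplus I_\xi).
\end{equation}
The operator $\theta(\xi)$ vanishes on $N_\xi$. It maps $W_x$ to $I_\xi$ and $I_\xi$ to $W_x$, so it preserves $W_x\oplus I_\xi$ and has trace zero there. Hence $\theta(\xi)\sigma(\xi)=0$, and Proposition~\ref{key} gives $2\,\delta(W)=\delta(M)\leq2r$.

\subsubsection{The harmonic map is holomorphic}

From now on $\delta(W)=r$ and $n\geq2$. By Proposition~\ref{key}\,(a), $\beta(\xi)$ has rank $r$ and~\eqref{line} holds for \emph{every} nonzero $\xi\in T$.

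\begin{lemma}\label{holomorphic}
We have $\gamma=0$.
\end{lemma}

\begin{proof}
Fix $x\in X$ and $\eta\in T_x$, and write $g=\gamma(\eta)$. Let $\xi\neq0$. By Proposition~\ref{key}\,(b) and~\eqref{line}, $\theta(\eta)^*$ preserves the lines $\det N_\xi$ and $\det(W_x\oplus I_\xi)$, hence the subspaces $N_\xi$ and $W_x\oplus I_\xi$. Its restriction to $W_x$ is $g^*:W_x\to V_x$. Therefore
\[
g^*(N_\xi)=0\qquad\text{and}\qquad g^*(W_x)\subset I_\xi .
\]
The first relation says that the image of $g$ is orthogonal to $N_\xi$. Fix $\xi_0\neq0$. The endomorphism $g\beta(\xi_0)$ of $W_x$ is the restriction of $\theta(\eta)\theta(\xi_0)$, which commutes with $\theta(\xi)$, so it preserves $N_\xi$. As its image is orthogonal to $N_\xi$, it vanishes on $N_\xi$.

Now let $v\in g^*(W_x)$. For each $\xi\neq0$ the equation $\beta(\xi)u=v$ has a solution $u$, unique modulo $N_\xi$. The vector
\[
\varphi(\xi)=g\beta(\xi_0)u\in W_x
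\]
is thus well defined. Since $\beta(\xi)$ has constant rank, $u$ can locally be chosen holomorphic in $\xi$, so $\varphi$ is holomorphic on $T_x\setminus\{0\}$. It extends to $T_x$ by Hartogs' theorem, because $n\geq2$. But $\varphi(\lambda\xi)=\lambda^{-1}\varphi(\xi)$, so $\varphi=0$. In particular $gv=\varphi(\xi_0)=0$. We have shown that $gg^*=0$, that is, $g=0$.
\end{proof}

\subsubsection{Conclusion}

Let $\xi,\eta\in T_x$ be orthogonal unit vectors and put $B=\beta(\eta)$. Let $P$ be the orthogonal projection of $W_x$ onto $N_\xi$, and $Q$ the orthogonal projection of $V_x$ onto $I_\xi^\perp$. Their ranks are $q-r$ and $p-r$. We have
\begin{equation}\label{corner}
QBP=0 .
\end{equation}
Indeed, suppose that $u\in N_\xi$ and $Bu\notin I_\xi$. For small $t\neq0$ the image of $\beta(\xi+t\eta)$ contains $Bu$ and an $r$-dimensional subspace close to $I_\xi$, which contradicts the maximality of $r$.

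Let $\nu$ and $\mu$ be unit vectors in $\det N_\xi$ and $\det(W_x\oplus I_\xi)$. Since $\gamma=0$, the operator $\theta(\eta)$ is $B$ on $W_x$ and $0$ on $V_x$. Expanding $\nu$ and $\mu$ in orthonormal bases of $N_\xi$, $W_x$ and $I_\xi$, we find that $\theta(\eta)\nu$ is orthogonal to $\nu$ and that
\[
|\theta(\eta)\nu|=\|BP\|,\qquad|\theta(\eta)\mu|=\|QB\| .
\]
By~\eqref{line}, Proposition~\ref{key}\,(c) therefore reads $\|BP\|^2+\|QB\|^2=r$. Together with~\eqref{corner}, this gives
\begin{equation}\label{defect}
\|\beta(\eta)\|^2=r+\|(1-Q)B(1-P)\|^2 .
\end{equation}

In particular $\|\beta(\eta)\|^2\geq r$ for every unit vector $\eta\in T$. By~\eqref{energy} and Lemma~\ref{holomorphic}, the mean value of $\|\beta(\eta)\|^2$ is $\delta(W)=r$. Hence $\|\beta(\eta)\|^2=r$ for all unit $\eta$, and (1) follows from~\eqref{energy}. The last term of~\eqref{defect} then vanishes, which means that
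\[
B=QB+(1-Q)BP .
\]
Taking ranks gives $r\leq(p-r)+(q-r)$, which is (2). If $r=q$, then $P=0$ and $B=QB$, so $I_\eta$ is orthogonal to $I_\xi$. The $q$-dimensional subspaces $I_{e_1},\dots,I_{e_n}$ of $V_x$ are thus pairwise orthogonal, and $p\geq qn$. This proves Theorem~\ref{reductive}.\qed

\subsection{Non reductive representations}\label{sec:nonred}

The second assertion below is a special case of~\cite{BIW}. It has an elementary proof here.

\begin{lemma}\label{nonreductive}
Every representation $\rho:\Gamma\to\U(p,q)$, $p\geq q\geq0$, satisfies $|\tau(\rho)|\leq q\vol(X)$. The inequality is strict if $\rho$ is not reductive.
\end{lemma}

\begin{proof}
We use induction on $q$. For $q=0$ the group is compact and $\tau(\rho)=0$. For reductive $\rho$, the inequality follows from Theorem~\ref{reductive} applied to $\rho$ and to $\bar\rho$.

If $\rho$ is not reductive, then $\C^{p,q}$ is not a semisimple $\Gamma$-module. Some invariant subspace $A$ is thus not complemented by $A^\perp$, and $A\cap A^\perp$ is an invariant totally isotropic subspace of dimension $k\geq1$. Let $J\subset E$ be the corresponding flat subbundle. The flat bundle $J^\perp/J$ defines a representation $\rho'$ in $\U(p-k,q-k)$.

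Choose a smooth complement $E'$ of $J$ in $J^\perp$. It is isometric to $J^\perp/J$, and its orthogonal complement $E''$ in $E$ has signature $(k,k)$ and contains $J$. Choose smooth negative definite subbundles $W'\subset E'$ and $W''\subset E''$, of ranks $q-k$ and $k$. The orthogonal projection $J\to W''$ is an isomorphism, because its kernel is both isotropic and positive definite. As $J$ is flat, $\delta(W'')=0$. Applying~\eqref{toledo} to $W'\oplus W''$ and to $W'$, we get $\tau(\rho)=\tau(\rho')$. By induction, $|\tau(\rho)|\leq(q-k)\vol(X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{geodesic} for $\SU(p,q)$}\label{sec:end}

Let $\rho:\Gamma\to\SU(p,q)$ be maximal. It is reductive by Lemma~\ref{nonreductive}, so there is an equivariant harmonic map $f$. If $\tau(\rho)>0$, then $q=\delta(W)\leq r\leq q$. By Theorem~\ref{reductive}, $f$ is holomorphic, $f^*\omega_{p,q}=q\,\omega$, and $p\geq qn$. If $\tau(\rho)<0$, the same applies to $\bar\rho$ and $\bar f$, and $f$ is antiholomorphic. This proves Theorem~\ref{main} for $\SU(p,q)$.

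For the corollary we may assume that $f$ is holomorphic. It is then an isometric immersion for the metric $q\,\omega$, whose holomorphic sectional curvature is $-1/q$. By the Gauss equation, this curvature is at most the ambient one, with equality in the direction $\xi$ only if the second fundamental form vanishes on $(\xi,\xi)$. The ambient curvature is at most $-1/q$ by~\eqref{curv}, so $f$ is totally geodesic. Geodesics of $\Y_{p,q}$ are globally minimizing, hence $f$ multiplies all distances by $\sqrt q$. Since $\Gamma$ acts freely and properly on $\HH$, $\rho$ is faithful and discrete.\qed

\section{Representations in the other classical Hermitian Lie groups}\label{sec:others}

The next statement completes the proof of Theorem~\ref{main}.

\begin{theo}\label{others}
Let $n\geq2$ and let $G$ be $\SO_0(p,2)$ $(p\geq3)$, $\Sp(m,\R)$ $(m\geq2)$ or $\SO^*(2m)$ $(m\geq4)$. Then $|\tau(\rho)|<\rk(\Y)\vol(X)$ for every $\rho:\Gamma\to G$.
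\end{theo}

We may assume that $\rho$ is reductive, by the usual semisimplification. Indeed, write the Zariski closure of $\rho(\Gamma)$ as the semidirect product of a Levi factor and of its unipotent radical. By~\cite[Proposition~2.6]{Ric}, some one-parameter subgroup of $G$ centralizes the former and contracts the latter to the identity. Conjugating $\rho$ by this subgroup gives a path ending at a reductive representation, which has the same Toledo invariant. Let then $f:\HH\to\Y$ be an equivariant harmonic map.

\subsection{Representations in $\SO_0(p,2)$}

The flat bundle $E$ has rank $p+2$ and carries a complex bilinear form $b$. The map $f$ gives a negative definite real plane in each fibre. Let $W$ be its complexification and $V$ the orthogonal complement of $W$. Then $W=L\oplus L'$, where $L$ and $L'$ are the two $b$-isotropic lines of $W$, and $L'\simeq L^{-1}$. The form $b$ and the subbundles $V$, $L$, $L'$ are $\nabla$-parallel, hence holomorphic. The operators $\theta(\xi)$ are skew for $b$ and exchange $V$ and $W$.

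The space $\Y$ is an open subset of the quadric of isotropic lines. In its bounded realization,
\[
\omega_\Y=-2i\,\partial\bar\partial\log\big(1-2|z|^2+|z\cdot z|^2\big),
\]
which is $2i$ times the curvature of the tautological line bundle. Hence $|\tau(\rho)|=|\delta(L)|\vol(X)$. As $\Y$ has rank $2$, and as $L$ and $L'$ play symmetric roles, it suffices to prove that $\delta(L)<2$. Below, $\ell$ denotes a nonzero vector of $L$.

Suppose first that $\sigma(\xi):\ell\otimes\ell\mapsto b(\theta(\xi)\ell,\theta(\xi)\ell)$ is not identically zero. Apply Proposition~\ref{key} with $r=2$, $M=L^2$, and $F=\OO_X$ with zero Higgs field. We get $\delta(L)\leq2$. Equality is impossible, since (c) would give $\sigma(\xi)=0$, against (a).

Otherwise $b(\theta(\xi)^2\ell,\ell)=0$ for all $\xi$. Since $\theta(\xi)^2\ell\in W$, this means that $\theta(\xi)^2\ell\in L$. Then $\sigma(\xi):\ell\otimes\ell\mapsto\ell\wedge\theta(\xi)\ell$ satisfies~\eqref{diag}, with $r=1$, $M=L^2$ and $F=\Lambda^2E$. If this $\sigma$ is not identically zero, then $\delta(L)\leq1$. If it is, then $\theta$ kills $L$, and the case $r=0$, applied to the inclusion $L\to E$, gives $\delta(L)\leq0$.\qed

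\subsection{Representations in $\Sp(m,\R)$ and $\SO^*(2m)$}\label{sec:SpSO}

In their standard realizations, both groups are subgroups of $\SU(m,m)$ stable under complex conjugation. The space $\Y$ is the totally geodesic complex submanifold of $\Y_{m,m}$ consisting of symmetric matrices for $\Sp(m,\R)$, and of skew-symmetric matrices for $\SO^*(2m)$. Its rank is $m$, respectively $\lfloor m/2\rfloor$.

On symmetric matrices the minimum of~\eqref{curv} is $-1$. On skew-symmetric ones it is $-1/2$, because their nonzero singular values come in equal pairs. Hence $\omega_{m,m}$ restricts to $\omega_\Y$ in the first case, and to $2\,\omega_\Y$ in the second. Put $R=m$ in the first case and $R=2\lfloor m/2\rfloor$ in the second. By~\eqref{toledo} and conjugation, we have to prove that $\delta(W)<R$, where $W$ is attached to $f$, seen as a harmonic map to $\Y_{m,m}$.

The vector $\beta(\xi)=\partial f(\xi)$ is tangent to $\Y$. After translation by an element of $G$, it is a symmetric, respectively skew-symmetric, matrix of size $m$, so its rank is at most $R$. Theorem~\ref{reductive} gives $\delta(W)\leq r\leq R$. If $\delta(W)=R$, then assertion (2) of that theorem gives
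\[
3R\leq2m .
\]
This is false when $R=m$. When $R=m-1$, it forces $m\leq3$. The proofs of Theorems~\ref{others} and~\ref{main} are complete.\qed

\begin{rema}
The case $m=3$ does occur, since $\SO^*(6)$ is locally isomorphic to $\SU(3,1)$. Assertion (2) of Theorem~\ref{reductive} is then an equality.
\end{rema}

\section{Manifolds with ample canonical bundle}

\begin{proof}[Proof of Corollary~\ref{ample}]
The numbers $\tau(\rho)$ and $\vol(X)$ depend only on the class of $\omega$. By the theorem of Aubin and Yau~\cite{Aub,Yau}, we may choose $\omega$ to be K\"ahler--Einstein, and our normalization of its class means that~\eqref{ricci} holds. This was the only information on the metric used in the proof of Theorem~\ref{main}, and in the proofs of Lemma~\ref{nonreductive} and Theorems~\ref{reductive} and~\ref{others}. These results therefore hold with $\Gamma=\pi_1(X)$ and with the universal cover of $X$ in place of $\HH$. The inequality follows.

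In case of equality, $G=\SU(p,q)$ with $p\geq qn$, and after complex conjugation if necessary, $f$ is holomorphic with $f^*\omega_{p,q}=q\,\omega$. By the Gauss equation and~\eqref{curv}, the holomorphic sectional curvature of $\omega$ is at most $-1$. In the direction of a unit vector $\xi\in T_x$ this curvature is $\frac12\la\Theta_T(\xi,\bar\xi)\xi,\xi\ra$. By the symmetries of a K\"ahler curvature tensor and by~\eqref{ricci}, its mean over the unit sphere of $T_x$ is
\[
\frac1{n(n+1)}\sum_{j,k}\la\Theta_T(e_j,\bar e_j)e_k,e_k\ra=-1 .
\]
It is thus constant and equal to $-1$. Hence $X$ is a quotient of $\HH$, and the argument of \S\ref{sec:end} applies.
\end{proof}

\end{document}
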